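\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Measurable rigidity for expanding group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonsingular measurable conjugacy between minimal expanding smooth group actions is a diffeomorphism, unless both actions preserve a flat volume along a foliation. This exception never occurs on $S^3$ or on spheres of even dimension, nor for an open and dense set of such actions of a free group on any closed manifold.
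\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group acting by $C^\infty$ diffeomorphisms on a closed connected Riemannian manifold $M$. The action is {\it minimal} if all orbits are dense. It is {\it expanding} if for every $x\in M$ there is $g\in\Gamma$ such that
$$
\|D_xg\,v\|>\|v\|\quad\text{for all non-zero } v\in T_xM.
$$
The model example is a cocompact lattice acting on the boundary of hyperbolic space. Unlike conformality, these two properties together survive $C^1$ perturbations, and every closed manifold carries such actions of free groups.

An expanding action preserves the class of the volume measure. The measurable rigidity problem asks whether this nonsingular action, with the topology forgotten, still determines the manifold and the smooth action. For M\"obius groups the answer is classical. Mostow~\cite{M} showed that an absolutely continuous boundary map between cocompact lattices is M\"obius. Sullivan~\cite[Theorem 5]{Su} and Tukia~\cite{T} replaced continuity by measurability and allowed groups of divergence type. Yue~\cite{Y} treated all rank one symmetric spaces, and Kim and Zimmer~\cite{KZ} recently obtained versions for flag manifolds. In these results both groups act through finite dimensional Lie groups.

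Here we prove measurable rigidity for nonlinear, nonconformal actions in every dimension. {\it If two minimal expanding actions are conjugate by a measurable map which preserves null sets, and one of them is not flat, then the conjugacy is a $C^\infty$ diffeomorphism.} Flatness is a degeneracy of the Jacobians which is defined in the next section. It is impossible on $S^3$ and on spheres of even dimension, it is impossible in the presence of a north--south element, and it fails for generic actions of free groups.

In dimension one, nonlinear results go back to the theorem of Shub and Sullivan on expanding maps of the circle~\cite{SS}; see~\cite[\S3.6]{N} for groups. Much less is known in higher dimensions. Rebelo~\cite{R} sketched a proof of measurable rigidity for certain non-discrete analytic groups containing a Morse--Smale element, when one of the two actions comes from a Lie group. Gogolev and Rodriguez Hertz~\cite{GRH} proved that an absolutely continuous {\it homeomorphism} between generic expanding maps is smooth. The obstacle for groups is that the classical arguments blow up small round balls around density points. Even the ergodicity theorems of~\cite{BFMS, FNR} require conformal or quasiconformal branches. There is also a second obstacle: a measurable conjugacy gives no reason for an element which expands in one action to expand in the other.

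We replace density points by a random walk. Each action has a contracting walk with a smooth stationary measure. An estimate in the manner of Yomdin~\cite{Yo} shows that this walk does not expand in the other action. A walk which occasionally switches between the two then contracts in both, and a Hopf argument shows that the conjugacy matches two smooth local volumes. We use two techniques from~\cite{GRH}: normalizing weights by an eigenfunction of the transfer operator, and passing from functions matched by the conjugacy to an invariant foliation.

Section~2 states the main theorem and its corollaries. Section~3 constructs the random walk. Sections~4 and~5 contain the proof of the main theorem, and Section~6 the proofs of the corollaries. Section~7 gives examples.

\section{The results}

All manifolds are closed, connected and of positive dimension. Smooth means $C^\infty$, and densities are positive. We write $m$ for the normalized Riemannian volume. For a density $\mu$ we put $J_\mu g=g^*\mu/\mu$, and we abbreviate $Jg=J_mg$.

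We call an action on $M$ {\it flat} if it preserves
\begin{enumerate}
\item a smooth foliation $\cF$ with leaves of positive dimension (the single leaf $M$ is allowed), and
\item a family $\cD$ of smooth densities, defined on open sets which cover $M$, such that the ratio of any two of them is locally constant along the leaves of $\cF$.
\end{enumerate}
In this case the forms $d\log(\Omega/m)|_{T\cF}$, $\Omega\in\cD$, define a leafwise $1$-form $\theta$ on $M$, and
\begin{equation}\label{eq_flat}
\theta=g^*\theta+d\log Jg|_{T\cF},\qquad g\in\Gamma.
\end{equation}

\begin{theorem}\label{main}
Let a countable group $\Gamma$ act smoothly on $M_1$ and $M_2$. Assume that both actions are minimal and expanding, and that at least one of them is not flat. Let $h\colon M_1\to M_2$ be a Borel map which is injective and equivariant on a set of full volume. If $h_*m_1$ and $m_2$ are not mutually singular, then $h$ coincides almost everywhere with a smooth diffeomorphism.
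\end{theorem}

\begin{remark}
The manifolds are not assumed to have the same dimension. Applied to a homeomorphism $h$, the theorem gives a dichotomy: a topological conjugacy is either smooth or totally singular.
\end{remark}

\begin{remark}
Flat minimal expanding actions exist (Example~\ref{ex_flat}). We do not know whether the conclusion can fail when both actions are flat, or when only one of them is expanding. Infinite differentiability is used in Lemmas~\ref{lem_yomdin} and~\ref{lem_cont}.
\end{remark}

Call a minimal expanding action {\it measurably rigid} if every nonsingular measurable conjugacy to another smooth minimal expanding action coincides almost everywhere with a smooth diffeomorphism.

\begin{corollary}\label{cor_spheres}
Every minimal expanding action on $S^1$, on $S^3$ or on a sphere of even dimension is measurably rigid. So is every minimal expanding action on a manifold $M$ with $H^1(M;\R)=0$ which preserves no smooth foliation $\cF$ with $2\le\dim\cF<\dim M$.
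\end{corollary}

A diffeomorphism $f$ is {\it north--south} if it has fixed points $p\ne q$ such that $f^n\to p$ locally uniformly on $M\setminus\{q\}$.

\begin{corollary}\label{cor_ns}
Every minimal expanding action with a north--south element is measurably rigid.
\end{corollary}

This covers all smooth expanding actions of a hyperbolic group on its boundary, when the boundary is a sphere.

We identify actions of the free group of rank $k\ge2$ with $k$-tuples of diffeomorphisms.

\begin{corollary}\label{cor_generic}
For every $M$, the minimal expanding actions of the free group of rank $k$ form a $C^1$ open set, which is non-empty for large $k$. It has a $C^2$ open and $C^\infty$ dense subset consisting of measurably rigid actions.
\end{corollary}

\section{The transfer operator and a contracting walk}

In this section we fix one minimal expanding action on a manifold $M$ of dimension $d$. A {\it sink} is a fixed point at which all eigenvalues have modulus less than one.

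\begin{lemma}\label{lem_finite}
There is a finite symmetric set $S_0\subset\Gamma$ which generates a minimal expanding group, and continues to do so after a $C^1$ small perturbation of its elements. Some element of $\Gamma$ has a sink. Countability of $\Gamma$ is not needed here.
\end{lemma}

\begin{proof}
By compactness there are a finite set $S_1$, $\lambda<1$ and a small $\delta>0$ such that for each $x$ some $g\in S_1$ satisfies $\|Dg^{-1}\|<\lambda$ on $\overline{B(gx,\delta)}$. Iterating, we get products $g_n$ of $n$ elements of $S_1$ such that
$$
g_n^{-1}B(g_nx,\delta)\subset B(x,\lambda^n\delta).
$$
So every non-empty open set invariant under $S_1$ and its inverses contains a $\delta$-ball. Cover $M$ by finitely many balls $B_j$ of radius $\delta/4$. Every $\delta$-ball contains one of them, and finitely many translates of each $B_j$ cover $M$. Let $S_0$ consist of $S_1$, the elements giving these translates, and their inverses. Then a non-empty open $S_0$-invariant set equals $M$. All the conditions used are $C^1$ open.

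Finally, pick $k<l$ with $l-k$ large and $\dist(g_kx,g_lx)<\delta/4$. Then $g_kg_l^{-1}$ contracts the closed ball of radius $\delta/2$ around $g_lx$ into itself.
\end{proof}

Fix any finite symmetric set $S\supset S_0$. The next statement is a version for groups of the smoothness of invariant densities of expanding maps~\cite{K,Sa}.

\begin{proposition}\label{prop_walk}
There are a $C^1$ density $\mu$ of mass one and positive $C^1$ functions $q_s$, $s\in S$, with $\sum_s q_s=1$, such that
$$
\sum_{s}s_*(q_s\mu)=\mu\qquad\text{and}\qquad\sum_{s}\int q_s(x)\log\|D_xs\|\,d\mu(x)<0.
$$
\end{proposition}

\begin{proof}
Put $k=d+3$. Take a smooth partition of unity indexed by $S$ and subordinate to the sets where $\|(D_xs)^{-1}\|<1$. Perturbing it, we get positive smooth functions $p_s$ with $\sum p_s=1$ and
\begin{equation}\label{eq_avg}
\sum_s p_s(x)\|(D_xs)^{-1}\|^k\le\lambda<1,\qquad x\in M.
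\end{equation}
Define the transfer operator by $(\cL\phi)\,m=\sum_s s_*(p_s\phi\,m)$. The chain rule, a change of variables and~\eqref{eq_avg} give
$$
\|\nabla^k\cL\phi\|_{L^1}\le\lambda\|\nabla^k\phi\|_{L^1}+C\|\phi\|_{W^{k-1,1}}\le\lambda'\|\nabla^k\phi\|_{L^1}+C'\|\phi\|_{L^1}
$$
with $\lambda'<1$. The second step is the interpolation inequality. Since $\cL$ is positive and preserves integrals, the sequence $\cL^n1$ is bounded in $W^{k,1}\subset C^2$. A subsequence of its Ces\`aro means converges in $C^1$ to a fixed point $\varrho\ge0$ with integral one. As all $p_s$ are positive, the open set $\{\varrho>0\}$ is $S$-invariant. Hence $\varrho>0$ everywhere.

Let $\mu=\varrho m$ and define $q_s$ by $s_*(q_s\mu)=p_{s^{-1}}\mu$. Then $\sum q_s\mu=(\cL\varrho)m=\mu$ and $\sum s_*(q_s\mu)=\mu$. Finally,
$$
\sum_s\int q_s\log\|Ds\|\,d\mu=\sum_s\int p_s\log\|(Ds)^{-1}\|\,d\mu\le\tfrac1k\log\lambda
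$$
by Jensen's inequality.
\end{proof}

Consider the walk which moves from $x$ to $sx$ with probability $q_s(x)$. Let $\bP_x$ be the law of the sequence of letters $\omega=(s_1,s_2,\dots)$, and let $\bP$ be the law of $(x,\omega)$ when $x$ has law $\mu$. The walk is stationary under $\bP$. We always write $F_n=s_n\cdots s_1$.

We say that $\omega$ {\it contracts} a ball $B$ centered at $x$ if $\sup_B\|DF_n\|$ decays exponentially and $\log(JF_n/JF_n(x))$ converges on $B$ with all derivatives. The {\it limit density} is then $\Omega=\lim F_n^*m/JF_n(x)$. It is smooth, and for every continuous density $\mu$ on $M$
\begin{equation}\label{eq_limit}
\frac{J_\mu F_n(y)}{J_\mu F_n(x)}\longrightarrow\frac{(\Omega/\mu)(y)}{(\Omega/\mu)(x)},\qquad y\in B.
\end{equation}

\begin{lemma}\label{lem_contract}
Let $(x_n,s_{n+1})_{n\ge0}$ be any stationary process in $M\times S$ with $x_{n+1}=s_{n+1}x_n$. Assume that $\bE\log\|D_{x_0}F_N\|<0$ for some $N$. Then $\omega$ contracts a ball around $x_0$ with positive probability, and almost surely if the process is ergodic.
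\end{lemma}

\begin{proof}
Let $\phi_j=\log\sup_{B(x_j,\delta)}\|D(s_{j+N}\cdots s_{j+1})\|$. For small $\delta$ we have $\bE\phi_0<0$. By Birkhoff's theorem, $\frac1n\sum_{j<n}\phi_j$ tends to a limit $-Nc<0$ with positive probability, and almost surely in the ergodic case. Fix such a realization.

Suppose that $\dist(F_jy,x_j)<\delta$ for all $j<n$, and let $k\le n$. Cut $s_n\cdots s_{k+1}$ into blocks of length $N$ in each of the $N$ possible ways, and average the resulting bounds. For every $\epsilon>0$ we get
\begin{equation}\label{eq_tail}
\log\|D_{F_ky}(s_n\cdots s_{k+1})\|\le C+\frac1N\sum_{j=k}^{n-1}\phi_j\le C_\epsilon+\epsilon n-c(n-k).
\end{equation}
The case $k=0$, $\epsilon=c/2$ shows, by induction on $n$, that the supposition holds for all $n$ and all $y$ in a small ball $B$ around $x_0$.

We claim that $\|\nabla^jF_n\|=O(e^{-(c-\epsilon)n})$ on $B$ for all $j\ge1$ and $0<\epsilon<c/2$. For $j=1$ this is~\eqref{eq_tail}. For $j\ge2$ the chain rule gives $\nabla^jF_{k+1}=Ds_{k+1}\nabla^jF_k+P_k$, where each term of $P_k$ has at least two factors which are lower derivatives of $F_k$. By induction $P_k=O(e^{-2(c-\epsilon)k})$. Solving the recursion and using~\eqref{eq_tail} proves the claim. Therefore the series $\sum_k\big(\log Js_{k+1}\circ F_k-\log Js_{k+1}(x_k)\big)$ converges with all derivatives.
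\end{proof}

We return to the walk of Proposition~\ref{prop_walk}. Let $G$ be the set of triples $(x,\omega,x')$ with $\sum_{n\ge0}\dist(F_nx,F_nx')<\infty$, equipped with the measure $\bP\times\mu$. The following lemma is a form of the Hopf argument.

\begin{lemma}\label{lem_hopf}
\begin{enumerate}
\item[(a)] A property which holds for $\bP$-almost every $(x,\omega)$ holds at $(x',\omega)$ for almost every $(x,\omega,x')\in G$.
\item[(b)] Let $f$ be a Borel map from $M$ to a compact metric space. There is an infinite set $I\subset\N$ such that for almost every $(x,\omega,x')\in G$
$$
\frac1n\sum_{k=1}^n\dist\big(f(F_kx),f(F_kx')\big)\to0,\qquad n\to\infty,\ n\in I.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_L\subset G$ be the set where the sum is at most $L$. The functions $\log q_s$ are Lipschitz. So $\bP_x[w]\le e^{CL}\bP_{x'}[w]$ whenever the cylinder $[w]$ contains some $\omega$ with $(x,\omega,x')\in G_L$. Hence for every Borel set $E$
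$$
(\bP\times\mu)\{(x,\omega,x')\in G_L:(x',\omega)\in E\}\le e^{CL}\,\bP(E).
$$
This proves (a). By stationarity, it also shows that the part of $G_L$ where $F_nx$ or $F_nx'$ lies outside a set $K$ has measure at most $(1+e^{CL})\mu(M\setminus K)$, for every $n$. By Lusin's theorem we may take $K$ compact, of almost full measure, with $f|_K$ continuous. Thus $\dist(f(F_nx),f(F_nx'))\to0$ in measure on $G$. The Ces\`aro means tend to zero in $L^1$, and so almost everywhere along a subsequence.
\end{proof}

\begin{corollary}\label{cor_ergodic}
The group generated by $S$ acts ergodically with respect to $m$. The walk is ergodic, and for $\bP$-almost every $(x,\omega)$ the sequence $\omega$ contracts a ball around $x$.
\end{corollary}

\begin{proof}
Let $f$ be the indicator function of an $S$-invariant set. By Lemmas~\ref{lem_contract} and~\ref{lem_hopf}(b), $f$ is almost everywhere constant on some ball. The translates of this ball cover $M$, which proves the first claim. A stationary Markov chain is ergodic if every set of states which it almost surely never leaves is trivial. Since all $q_s$ are positive, such sets are $S$-invariant. So the walk is ergodic, and Lemma~\ref{lem_contract} applies with $N=1$.
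\end{proof}

\section{Proof of the Main Theorem: matching volumes}

The proof of Theorem~\ref{main} has two steps. In this section we show that $h$ matches two smooth local volumes on a set of positive measure. Flatness plays no role until the next section.

\subsection{The setup}
Choose an invariant Borel set $X\subset M_1$ of full volume on which $h$ is injective and equivariant. By Corollary~\ref{cor_ergodic}, the quasi-invariant measures $h_*m_1$ and $m_2$ are ergodic. They are not singular, so they are equivalent. Thus $h\colon X\to h(X)$ is a Borel isomorphism which preserves null sets in both directions, and the roles of the two actions are symmetric. We will discard invariant null sets from $X$ when convenient.

Take one set $S$ which works for both actions, and let $\mu_i$, $q^i_s$ be given by Proposition~\ref{prop_walk} for $M_i$. Using $h$, we regard both walks as walks on $X$. Their stationary measures are $\nu_1=\mu_1$ and $\nu_2=h^*\mu_2$. Write $\nu_2=e^u\nu_1$. Computing $g^*\nu_2$ in two ways gives
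\begin{equation}\label{eq_cocycle}
u(gx)-u(x)=\log J_{\mu_2}g(hx)-\log J_{\mu_1}g(x),\qquad g\in\Gamma,\ x\in X.
\end{equation}
The function $u$ is only measurable. However, the functions $u\circ s-u$ and $\log q^i_s$, $s\in S$, are Lipschitz for the metric
$$
\hat d(x,x')=\dist(x,x')+\dist(hx,hx').
$$

\subsection{Exponents in the other action}
Let $\chi_{ij}$ be the top Lyapunov exponent on $M_j$ of the $i$-th walk. By Kingman's theorem it is the limit of $\frac1n\log\|DF_n\|$, almost surely and in the mean, where the derivative is taken at the starting point in $M_j$. Proposition~\ref{prop_walk} gives $\chi_{11},\chi_{22}<0$. To bound the other two exponents we use Yomdin's reparametrization of curves~\cite{Yo}.

\begin{lemma}\label{lem_yomdin}
Fix $\omega\in S^\N$, a sequence $y_k\in M_2$, an infinite set $I\subset\N$ and $\chi>0$. Let $Y$ be the set of $y\in M_2$ such that, as $n\to\infty$ in $I$,
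$$
\frac1n\sum_{k=1}^n\dist(F_ky,y_k)\to0\qquad\text{and}\qquad\frac1n\log\|D_yF_n\|\to\chi.
$$
Then $m_2(Y)=0$.
\end{lemma}

\begin{proof}
Embed $M_2$ in a Euclidean space, and extend the elements of $S$ to compactly supported smooth maps of this space. Let $R\ge2$ bound their first derivatives. Fix $r\geq 2$ and $N$. Call a curve $\sigma$, affinely parametrized by $[0,1]$, {\it small} if $|\sigma^{(j)}|\le\delta$ for $1\le j\le r$.

Let $\Phi$ be a composition of $N$ generators and let $\sigma$ be small. If $\delta=\delta(r,N)$ is small enough, then $|(\Phi\circ\sigma)^{(j)}|\le2R^N\delta$ for $1\le j\le r$, since all terms except $D\Phi\,\sigma^{(j)}$ are $O(\delta^2)$. This has two consequences.
\begin{enumerate}
\item[(i)] The interval $[0,1]$ is covered by at most $3R^N$ intervals on which $\Phi\circ\sigma$ is small.
\item[(ii)] For any point $p$, the set $\{|\Phi\circ\sigma-p|\le\delta\}$ is covered by at most $\kappa R^{N/r}$ such intervals, where $\kappa\ge1$ depends only on $r$.
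\end{enumerate}
For (i), subdivide evenly. For (ii), first subdivide into at most $3R^{N/r}$ intervals, so that the $r$-th derivative is at most $\delta$ after reparametrization. On each of them the curve is within $\delta$ of a polynomial $P$ of degree $r-1$. The set $\{|P-p|\le2\delta\}$ consists of at most $2r$ intervals. On each of these the curve is within $3\delta$ of $p$, so after reparametrization the Landau--Kolmogorov inequality bounds its first $r$ derivatives by $C(r)\delta$. One more even subdivision proves (ii).

Now choose $r$, then $N$, then $\eta>0$, so that
$$
2\kappa R^{N/r}(3R^N)^\eta\le e^{\chi N/3}.
$$
Let $Y_l$ be the set of $y$ such that $\|D_yF_{lN}\|\ge e^{2\chi lN/3}$ and such that $|F_{jN}y-y_{jN}|>\delta$ for at most $\eta l$ indices $j\le l$. Every point of $Y$ belongs to infinitely many $Y_l$.

Let $\sigma$ be a small curve in $M_2$. There are at most $2^l$ possible sets of exceptional indices. For each of them apply (i) at the exceptional steps and (ii) at the others. This covers $\sigma^{-1}(Y_l)$ by at most $e^{\chi lN/3}$ intervals on which $F_{lN}\circ\sigma$ is small. Hence
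$$
\int_{\sigma^{-1}(Y_l)}|(F_{lN}\circ\sigma)'|\le\delta e^{\chi lN/3}.
$$
Cover $M_2$ by finitely many cubes whose coordinate segments are small. By Fubini's theorem $\int_{Y_l}\|DF_{lN}\|\,dm_2\le Ce^{\chi lN/3}$. So $m_2(Y_l)\le Ce^{-\chi lN/3}$, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem_cross}
$\chi_{12}\le0$ and $\chi_{21}\le0$.
\end{lemma}

\begin{proof}
Suppose that $\chi_{12}>0$. Take a typical $(x,\omega)$ for the first walk, and a ball $B\subset M_1$ around $x$ which $\omega$ contracts. Apply Lemma~\ref{lem_hopf}(a) to Kingman's theorem, and Lemma~\ref{lem_hopf}(b) to $f=h$. For almost every $x'\in B$, the point $hx'$ then lies in the set $Y$ of Lemma~\ref{lem_yomdin}, with $y_k=F_khx$ and $\chi=\chi_{12}$. But these points form a set of positive volume. The other inequality is symmetric.
\end{proof}

\subsection{A walk which contracts in both actions}
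For $a\in\R$ and $0\le\epsilon\le1/2$ we define a walk on $X\times\{1,2\}$. Put
$$
\beta_1(t)=\frac{e^t}{1+e^t},\qquad\beta_2(t)=\frac1{1+e^t}.
$$
At the state $(x,i)$, first change the index with probability $\epsilon\beta_i(u(x)+a)$. Then, if the index is now $j$, move to $(sx,j)$ with probability $q^j_s(x)$. The switching rule is Barker's~\cite{B}. Since
$$
\beta_1(u+a)\,\nu_1=\beta_2(u+a)\,e^a\nu_2,
$$
both half-steps preserve the measure $\nu_1\oplus e^a\nu_2$. We normalize this measure to get a stationary walk. For $\epsilon>0$ all transitions have positive probability, so the walk is ergodic by Corollary~\ref{cor_ergodic}.

For $\epsilon=0$, the expectation of $\frac1N\log\|DF_N\|$ on $M_j$ converges as $N\to\infty$ to
$$
\frac{\chi_{1j}+e^a\chi_{2j}}{1+e^a},
$$
uniformly in $a\in[0,1]$. By Lemma~\ref{lem_cross} this limit is negative for $j=1,2$. Fix a large $N$. A switch occurs during the first $N$ steps with probability at most $N\epsilon$. So we can fix $\epsilon>0$ such that both expectations are negative for all $a\in[0,1]$. By Lemma~\ref{lem_contract}, for these $a$ almost every path contracts both a ball around $x$ and a ball around $hx$.

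\subsection{The cohomological equation}
We now solve~\eqref{eq_cocycle}. As in the measurable Liv\v{s}ic theorem~\cite{L}, we compare $u$ along two asymptotic orbits at times when both lie in a Lusin set. The difficulty is that the transition probabilities involve $u$ itself, so a path which is typical for one point need not be typical for its neighbor. Averaging over $a$ removes this difficulty.

\begin{proposition}\label{prop_volumes}
There are balls $B_i\subset M_i$ and smooth densities $\Omega_i$ on $B_i$ such that the set $A=X\cap B_1\cap h^{-1}(B_2)$ has positive volume and $h^*\Omega_2=\Omega_1$ on $A$.
\end{proposition}

\begin{proof}
From now on a path $\omega$ records both indices and letters. Let $\bP^a_x$ be its law when the walk starts at $(x,1)$. Let $\bQ$ be the law of $(a,x,x',\omega)$, where $a$ is uniform in $[0,1]$, the points $x,x'$ have law $\nu_1$, these three are independent, and $\omega$ has law $\bP^a_x$. Write
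$$
x_n=F_nx,\qquad x'_n=F_nx',\qquad \Delta_n=u(x'_n)-u(x_n).
$$
Let $G_L$ be the event that $|\Delta_0|\le L$ and $\sum_{n\geq 0}(n+1)\,\hat d(x_n,x_n')\le L$. It does not involve $a$. We claim that for all $n$ and all Borel sets $E\subset X$
\begin{equation}\label{eq_typical}
\bQ\big(G_L\cap\{x'_n\in E\}\big)\le C_L\,(\nu_1+\nu_2)(E).
\end{equation}

Fix $x,x'$ and a word $w$ of length $n$ which begins some path in $G_L$. By~\eqref{eq_cocycle} we have $|\Delta_{k+1}-\Delta_k|\le C\hat d(x_k,x'_k)$. Therefore
$$
|\Delta_n|\le(C+1)L\qquad\text{and}\qquad\sum_{k<n}|\Delta_k-\Delta_n|\le CL.
$$
Compare the walk from $x$ with parameter $a$ to the walk from $x'$ with parameter $a-\Delta_n$. At step $k$ the arguments of $\beta_i$ differ by $\Delta_k-\Delta_n$. The functions $\log\beta_i$, $\log(1-\epsilon\beta_i)$ and $\log q^i_s$ are Lipschitz, so
$$
\bP^a_x[w]\le C'_L\,\bP^{a-\Delta_n}_{x'}[w].
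$$
The number $\Delta_n$ depends on $x,x',w$, but not on $a$. With $T=(C+1)L+1$ we get
$$
\int_0^1\bP^a_x[w]\,da\le C'_L\int_{-T}^T\bP^{b}_{x'}[w]\,db.
$$
Sum over the words which send $x'$ into $E$, and integrate over $x$ and $x'$. By stationarity,
$$
\int\bP^b_{x'}(x'_n\in E)\,d\nu_1(x')\le(\nu_1+e^b\nu_2)(E),
$$
and~\eqref{eq_typical} follows.

Stationarity also gives $\bQ(x_n\in E)\le(\nu_1+e\,\nu_2)(E)$. Take $E$ to be the complement of a large compact set on which $u$ is continuous. We conclude that $\Delta_n\to0$ in measure on $\bigcup_LG_L$. The sequence $\Delta_n$ converges pointwise there, so its limit vanishes almost everywhere.

Now fix a typical $(a,x,\omega)$, with contracted balls $B_1\ni x$ and $B_2\ni hx$ and limit densities $\Omega_1,\Omega_2$. We may assume that $(x,hx)$ lies in the support of $(\mathrm{id},h)_*\nu_1$, so that $A$ has positive volume. Every $x'\in A$ gives a point of some $G_L$. By~\eqref{eq_cocycle} and~\eqref{eq_limit},
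$$
\lim_n\Delta_n=u(x')+\log\frac{\Omega_2}{\mu_2}(hx')-\log\frac{\Omega_1}{\mu_1}(x')+\mathrm{const},
$$
where the constant does not depend on $x'$. The left side vanishes for almost every $x'\in A$. So $h^*\Omega_2$ is a constant multiple of $\Omega_1$ on $A$, and it remains to rescale $\Omega_1$.
\end{proof}

\section{Proof of the Main Theorem: matching functions}

By symmetry we may assume that the action on $M_1$ is not flat. From now on we use only the first walk.

For $x\in X$ let $\Gamma(x)=\{g\in\Gamma:gx\in A\}$. By ergodicity we may assume that $\Gamma(x)$ is never empty. For $g,g'\in\Gamma$ consider the smooth functions
$$
\psi^i_{g,g'}=\log\frac{g^*\Omega_i}{g'^*\Omega_i}\qquad\text{on } g^{-1}B_i\cap g'^{-1}B_i.
$$
By Proposition~\ref{prop_volumes} they match: after discarding a null set,
\begin{equation}\label{eq_match}
\psi^1_{g,g'}(x)=\psi^2_{g,g'}(hx)\qquad\text{whenever } g,g'\in\Gamma(x).
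\end{equation}
Following~\cite{GRH}, we consider their common kernel
$$
E(x)=\bigcap_{g,g'\in\Gamma(x)}\ker d_x\psi^1_{g,g'}\subset T_xM_1.
$$
Since $\Gamma(gx)=\Gamma(x)g^{-1}$, the measurable field $E$ is invariant. So its dimension is almost everywhere constant.

\subsection{The kernel is trivial}

\begin{lemma}\label{lem_kernel}
$E=0$ almost everywhere.
\end{lemma}

\begin{proof}
Suppose that $\dim E>0$. Define $\theta(x)\in E(x)^*$ as the restriction of $d_x\log(g^*\Omega_1/m_1)$, where $g\in\Gamma(x)$. It does not depend on the choice of $g$, and
\begin{equation}\label{eq_theta}
\theta=g^*\theta+d\log Jg|_E,\qquad g\in\Gamma.
\end{equation}
Let $\cD$ be the family of all smooth densities $\Omega$ on non-empty open subsets of $M_1$ such that $d\log(\Omega/m_1)|_E=\theta$ almost everywhere. By~\eqref{eq_theta} this family is invariant.

We show that $\cD$ is not empty. Let $Z$ be a set of positive volume on which $\theta$ is bounded. Take a typical $(x,\omega)$, with contracted ball $B$ and limit density $\Omega$. By Birkhoff's theorem and Lemma~\ref{lem_hopf}(a), almost every $x'\in B$ satisfies $F_nx'\in Z$ for infinitely many $n$. Along these times $(F_n^*\theta)(x')\to0$. Putting $g=F_n$ in~\eqref{eq_theta} and passing to the limit, we see that $\Omega\in\cD$. By minimality the domains of the members of $\cD$ cover $M_1$.

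For every $x\in M_1$ let $\hat E(x)$ be the intersection of the kernels of $d_x\log(\Omega/\Omega')$, over all $\Omega,\Omega'\in\cD$ defined at $x$. The set where $\dim\hat E$ is smallest is open and invariant, so it equals $M_1$. Thus $\hat E$ is locally the kernel of a submersion whose components are finitely many of the functions $\log(\Omega/\Omega')$. It is therefore tangent to an invariant smooth foliation $\cF$. The differentials of these components vanish on $E$ almost everywhere, so $\dim\cF\ge\dim E>0$. The pair $(\cF,\cD)$ shows that the action is flat, a contradiction.
\end{proof}

\subsection{Smoothness on a set of positive volume}
Let $d=\dim M_1$. By Lemma~\ref{lem_kernel} and countability, there are $g_0,\dots,g_d\in\Gamma$ with the following property. For $x$ in a set of positive volume, all $g_j$ belong to $\Gamma(x)$ and the covectors $d_x\psi^1_{g_j,g_0}$, $1\le j\le d$, are independent. Put
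$$
\Psi_i=(\psi^i_{g_1,g_0},\dots,\psi^i_{g_d,g_0}).
$$
Choose an open set $U_1$ which meets this set in positive volume and on which $\Psi_1$ is an embedding. Let $U_2=\Psi_2^{-1}(\Psi_1U_1)$ and $\Phi=(\Psi_1|_{U_1})^{-1}\circ\Psi_2\colon U_2\to U_1$. The set $Z=X\cap U_1\cap h^{-1}(U_2)$ has positive volume, and~\eqref{eq_match} gives
\begin{equation}\label{eq_inverse}
\Phi(hx)=x,\qquad x\in Z.
\end{equation}
By Sard's theorem, $\Phi$ is a submersion at $hx$ for almost every $x\in Z$. It is injective on $h(Z)$, which has positive volume. Fubini's theorem in a submersion chart forces $\dim M_2=d$. After shrinking $U_2$, and $Z$ with it, we may assume that $\Phi$ is an open embedding. So $h$ agrees with the smooth map $\Phi^{-1}$ on the set $Z$ of positive volume.

\subsection{Completing the proof}

\begin{lemma}\label{lem_cont}
The map $h$ coincides almost everywhere with a continuous map.
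\end{lemma}

\begin{proof}
Embed $M_2$ in a Euclidean space and extend the generators as in Lemma~\ref{lem_yomdin}. In this proof only, we shrink $Z$ so that there is a smooth map $H$ from $M_1$ to this space which equals $\Phi^{-1}$ near $\overline Z$. For each word $g$ in $S$, the maps $H\circ g$ and $g\circ H$ agree on $Z\cap g^{-1}Z$. So they have the same Taylor series at every density point of this set. We discard the orbits of the remaining points, which form a null set.

Take a typical $(x,\omega)$ and a contracted ball $B$, with $\diam F_n(B)\le Ce^{-cn}$. Let $n_1<n_2<\cdots$ be the times when $F_nx\in Z$. They have positive density, so $n_{j+1}/n_j\to1$. For large $j$ the map
$$
H_j=F_{n_j}^{-1}\circ H\circ F_{n_j}\colon B\to M_2
$$
is well defined. With $g=F_{n_{j+1}}F_{n_j}^{-1}$ we have
$$
F_{n_{j+1}}\circ H_{j+1}=H\circ g\circ F_{n_j},\qquad F_{n_{j+1}}\circ H_j=g\circ H\circ F_{n_j}.
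$$
The $C^r$ norms of $H\circ g$ and $g\circ H$ are at most $C_r^{\,n_{j+1}-n_j}$, and their Taylor series at $F_{n_j}x$ coincide. If $R$ is a Lipschitz constant for the generators, then for every $r$
$$
\sup_B\dist(H_{j+1},H_j)\le C_r'\,R^{\,n_{j+1}}\,C_r^{\,n_{j+1}-n_j}\,e^{-crn_j}.
$$
For $r>(\log R)/c$ this is summable. So $H_j$ converges uniformly on $B$.

By Lemma~\ref{lem_hopf}(b), applied to the indicator function of $Z$, almost every $x'\in B$ satisfies $F_{n_j}x'\in Z$ for infinitely many $j$. For these $j$ we have $H_j(x')=hx'$. Hence $h$ agrees with the continuous map $\lim H_j$ almost everywhere on $B$. By equivariance $h$ has a continuous version on every translate of $B$. These translates cover $M_1$, and the versions agree on overlaps.
\end{proof}

Replace $h$ by its continuous version, which is equivariant everywhere. The set $U_1\cap h^{-1}(U_2)$ is now open and non-empty, and $h=\Phi^{-1}$ on it by~\eqref{eq_inverse}. By minimality $h$ is a smooth local diffeomorphism at every point, hence a covering. It is injective on a set of full volume, so it has one sheet. This proves Theorem~\ref{main}.\qed

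\section{Proofs of Corollaries}

In each case it suffices to show that the action is not flat.

Suppose that an action preserves a pair $(\cF,\cD)$. Dividing the members of $\cD$ by the transverse Lebesgue densities of foliation charts gives local densities on the leaves with locally constant ratios. We call these densities, and their constant multiples, {\it flat}. The action permutes them. On the universal cover of a leaf there is a flat density, unique up to a constant. By compactness of $M$, its logarithmic derivative with respect to the Riemannian density is uniformly bounded.

\begin{proof}[Proof of Corollary~\ref{cor_spheres}]
We first show that $\dim\cF\ne1$. Otherwise every bounded interval $I$ in the universal cover of a leaf carries a flat probability measure. Let $\mu_I$ be its projection to $M$, so that $g_*\mu_I=\mu_{gI}$. If $I$ has length at least one, cut it into arcs of length comparable to a fixed small number. On each arc the flat density is comparable to a constant. Hence $\mu_I$ gives mass at most $C\epsilon$ to every ball of radius $\epsilon$, with $C$ independent of $I$.

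Cover $M$ by translates $V_1,\dots,V_k$ of a small neighborhood of a sink, and fix $\epsilon<1/(Ck)$. Choose $g_j$ which maps $V_j$ into a ball of radius $\epsilon$. Then choose $I$ so long that all $g_jI$ have length at least one. We get $\mu_I(V_j)=\mu_{g_jI}(g_jV_j)<1/k$ for all $j$, which is absurd. This also settles the case of $S^1$.

Next suppose that $H^1(M;\R)=0$ and that $\cF$ has a single leaf. Then the closed form $\theta$ in~\eqref{eq_flat} is exact, so there is a global flat density. Each element multiplies it by a constant, which equals one because the total mass is finite. This contradicts the existence of a sink, and proves the second statement.

The tangent bundle of a sphere of even dimension has no non-zero proper subbundle, because its Euler class is non-zero. On $S^3$ it remains to exclude $\dim\cF=2$. By Novikov's theorem such a foliation has a Reeb component, and by Haefliger's theorem the union of its compact leaves is closed (see~\cite{CC}). This union is a non-empty proper closed invariant set, contrary to minimality.
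\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_ns}]
Suppose that the action is flat, and let $f$ be north--south. By the previous proof $\dim\cF\ge2$. Let $D$ be a small closed disc around $p$ in its leaf. Replacing $f$ by a power, we may assume that $f(D)$ lies in the interior of $D$. Then $W=\bigcup_nf^{-n}(D)$ is a simply connected $f$-invariant open subset of the leaf. It carries a flat density $\lambda$, and $f^*\lambda=c\lambda$ for a constant $c$.

For large $n$ the connected set $W\setminus f^{-n}(D)$ lies in a small foliation chart around $q$, and hence in a single plaque. So $\lambda(W)<\infty$, and $c=1$. This contradicts $\lambda(fD)<\lambda(D)$.
\end{proof}

For the last corollary we need a criterion which involves finitely many elements. Let $f$ have a sink $p$ with basin $W$. For $gx\in W$ put
$$
\vartheta_g(x)=\lim_{n\to\infty}d_x\log J(f^ng)=d_x\log Jg+\sum_{n\ge0}\big((f^ng)^*d\log Jf\big)(x).
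$$
The series converges exponentially, and its sum depends continuously on $f$ and $g$ in the $C^2$ topology.

\begin{lemma}\label{lem_criterion}
If $\vartheta_{g_0}(x),\dots,\vartheta_{g_d}(x)$ are affinely independent for some $x$ and some $g_0,\dots,g_d$, where $d=\dim M$, then the action is not flat.
\end{lemma}

\begin{proof}
For a flat action, apply~\eqref{eq_flat} to $f^ng_j$ and let $n\to\infty$. All the covectors $\vartheta_{g_j}(x)$ then have the same restriction $\theta(x)$ to $T_x\cF\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_generic}]
Openness follows from Lemma~\ref{lem_finite}. The same lemma, applied to the group of all diffeomorphisms of $M$, gives examples for large $k$. The condition of Lemma~\ref{lem_criterion} is $C^2$ open, and we show that it is dense.

Choose $f$ with a sink $p$, a point $x\in W$, and let $g_0$ be the identity. Suppose that $\vartheta_{g_0}(x),\dots,\vartheta_{g_l}(x)$ are affinely independent and $l<d$. It suffices to obtain one more independent covector by an arbitrarily small perturbation.

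Make the orbit of $x$ into a graph, with an edge from $z$ to $sz$ for each free generator $s$, and fix words for $f$ and the $g_j$. Reading $g_j$ and then $f,f,\dots$ gives an infinite path from $x$. It accumulates only on the finite set $C$ visited by the word $f$ from $p$. The covector $\vartheta_{g_j}(x)$ depends only on the $2$-jets of the generators along this path. By minimality there is a vertex $y$ outside the closure of these $l+1$ paths. Take a shortest path from $x$ to $y$. Its last edge $e$ goes from $s^{-1}y$ to $y$, where $s$ is a generator or its inverse.

Remove $e$, and let $Y$ be the component of $y$. We claim that $Y$ is infinite. If $s^{-1}y\in Y$, then $Y$ is the whole orbit. Otherwise $s$ maps $Y$ injectively into $Y\setminus\{y\}$. The accumulation points of $Y$ therefore form a non-empty closed set. This set is invariant, since only one edge was removed, so $Y$ is dense. Continue the path from $y$, avoiding $e$, to a point so close to $p$ that reading $f,f,\dots$ from there never meets $y$. We obtain an element $g$ whose infinite path crosses $e$ exactly once.

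Replace $s$ by $\tau\circ s$, where $\tau$ is a diffeomorphism close to the identity with $\tau(y)=y$ and $D_y\tau=\mathrm{id}$. We take $\tau$ supported in a ball which misses $C$ and contains no vertex of the $l+2$ paths other than $y$. The covector $d_y\log J\tau$ can be any small covector. The paths, the sink and the $\vartheta_{g_j}(x)$ do not change, while $\vartheta_g(x)$ changes by a pullback of $d_y\log J\tau$. So we can place $\vartheta_g(x)$ outside the affine span of the others.
\end{proof}

\section{Examples}

\begin{example}[Projective actions]
Let $\Gamma<SL(d+1,\R)$ be a countable group whose action on $\R P^d$ is minimal and expanding, for instance a cocompact lattice or a dense subgroup. Take $f\in\Gamma$ with a sink. Its basin is an affine chart $\{\ell\ne0\}$, where $\ell$ is a linear form, and $f$ is linear in this chart. If $\Omega$ is the Lebesgue density of the chart, then $\vartheta_g=d\log(g^*\Omega/m)$. Hence
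$$
\vartheta_g-\vartheta_{g'}=(d+1)\,d\log\Big|\frac{\ell\circ g'}{\ell\circ g}\Big|.
$$
By minimality the forms $\ell\circ g$ have no common kernel, so $d+1$ of them form a basis. Their ratios are local coordinates, and Lemma~\ref{lem_criterion} applies. Thus the action is measurably rigid among all smooth minimal expanding actions, projective or not. If $\Gamma$ is finitely generated, the same holds for all $C^2$ close actions.
\end{example}

\begin{example}[Singular conjugacies]
Two distinct points in the Teichm\"uller space of a closed surface give minimal expanding actions on the circle which are topologically conjugate, but not smoothly conjugate. So the assumption on $h_*m_1$ in Theorem~\ref{main} cannot be dropped, even for homeomorphisms.
\end{example}

\begin{example}[A flat action]\label{ex_flat}
Let $M$ be the quotient of $\R^d\setminus\{0\}$, $d\ge2$, by $x\mapsto2x$. Consider the volume preserving diffeomorphisms of $\R^d\setminus\{0\}$ which commute with this map. They include all volume preserving isotopies supported in a small ball and repeated at every scale. So they act transitively on frames of determinant one.

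In particular, for each $x$ one of them sends $x$ to $x/2$ with derivative the identity. On $M$ it fixes the class of $x$ with derivative $2\,\mathrm{id}$. The induced action on $M$ is thus transitive and expanding, and Lemma~\ref{lem_finite} gives a finitely generated minimal expanding subgroup. This subgroup is flat: take the foliation with one leaf, and let $\cD$ consist of the constant multiples of the Lebesgue density in the natural charts.
\end{example}

\begin{thebibliography}{BFMS}

\bibitem[B]{B} A. A. Barker, {\it Monte Carlo calculations of the radial distribution functions for a proton-electron plasma.} Austral. J. Phys. 18 (1965), 119--133.

\bibitem[BFMS]{BFMS} P. G. Barrientos, A. Fakhari, D. Malicet, A. Sarizadeh, {\it Expanding actions: minimality and ergodicity.} arXiv:1307.6054.

\bibitem[CC]{CC} A. Candel, L. Conlon, {\it Foliations I, II.} Graduate Studies in Mathematics 23 and 60, AMS, 2000 and 2003.

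\bibitem[FNR]{FNR} A. Fakhari, M. Nassiri, H. Rajabzadeh, {\it Stable local dynamics: expansion, quasi-conformality and ergodicity.} arXiv:2102.09259.

\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz, {\it Smooth rigidity for very non-algebraic expanding maps.} J. Eur. Math. Soc. 25 (2023).

\bibitem[KZ]{KZ} D. M. Kim, A. Zimmer, {\it Rigidity for Patterson--Sullivan systems with applications to random walks and entropy rigidity.} arXiv:2505.16556.

\bibitem[K]{K} K. Krzy\.zewski, {\it Some results on expanding mappings.} Ast\'erisque 50 (1977), 205--218.

\bibitem[L]{L} A. N. Liv\v{s}ic, {\it Cohomology of dynamical systems.} Math. USSR Izv. 6 (1972), 1278--1301.

\bibitem[M]{M} G. D. Mostow, {\it Strong rigidity of locally symmetric spaces.} Annals of Mathematics Studies 78, Princeton University Press, 1973.

\bibitem[N]{N} A. Navas, {\it Groups of circle diffeomorphisms.} University of Chicago Press, 2011.

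\bibitem[R]{R} J. C. Rebelo, {\it On the ergodic theory of certain non-discrete actions and topological orbit equivalences.} arXiv:1303.6373.

\bibitem[Sa]{Sa} R. Sacksteder, {\it The measures invariant under an expanding map.} Lecture Notes in Math. 392, Springer, 1974, 179--194.

\bibitem[SS]{SS} M. Shub, D. Sullivan, {\it Expanding endomorphisms of the circle revisited.} Ergodic Theory Dynam. Systems 5 (1985), 285--289.

\bibitem[Su]{Su} D. Sullivan, {\it Discrete conformal groups and measurable dynamics.} Bull. Amer. Math. Soc. 6 (1982), 57--73.

\bibitem[T]{T} P. Tukia, {\it A rigidity theorem for M\"obius groups.} Invent. Math. 97 (1989), 405--431.

\bibitem[Yo]{Yo} Y. Yomdin, {\it Volume growth and entropy.} Israel J. Math. 57 (1987), 285--300.

\bibitem[Y]{Y} C. Yue, {\it Mostow rigidity of rank 1 discrete groups with ergodic Bowen--Margulis measure.} Invent. Math. 125 (1996), 75--102.

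\end{thebibliography}

\end{document}
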